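\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\newtheorem{letcor}[letthm]{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Prop]{Example}
\newtheorem{conj}{Conjecture}

\newcommand{\PB}{\mathsf{P}^1_K}
\newcommand{\PK}{\mathbb{P}^1(K)}
\newcommand{\HK}{\mathbb{H}_K}
\newcommand{\cO}{\mathcal{O}_K}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Maximal entropy and repelling cycles]{Maximal entropy and repelling cycles in wild non-Archimedean dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

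\begin{abstract}
We show that the uniqueness theorem of Lyubich and Ma\~n\'e fails in non-Archimedean dynamics. Over every complete algebraically closed field of positive residue characteristic, $\mathbb{C}_p$ included, and for every $k$, there is an open set of polynomials with exactly $k$ ergodic measures of maximal entropy. This disproves a conjecture of Favre and Rivera-Letelier. We also settle Hsia's repelling density problem in positive characteristic. A rational map with a classical Julia point always has a classical repelling periodic point, and either such points are dense in the Julia set or there are at most two of them. Both alternatives occur.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Measures of maximal entropy}
A complex rational map of degree at least two has exactly one measure of maximal entropy, its equilibrium measure. This is a theorem of Lyubich~\cite{Lyu} and Ma\~n\'e~\cite{Man}.

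Throughout the paper, $K$ is an algebraically closed field, complete for a non-trivial non-Archimedean absolute value. We write $\PB$ for the Berkovich projective line and $\HK=\PB\setminus\PK$. The points of $\PK$ are called \emph{classical}. A rational map $R\in K(z)$ of degree $d\ge2$ acts on $\PB$, with Julia set $J_R$ and equilibrium measure $\rho_R$. Favre and Rivera-Letelier showed in~\cite{FR10} that the topological entropy $\htop(R)$ equals that of $R|_{J_R}$. They also found that it may be smaller than $\log d$, and that the entropy of $\rho_R$ may be smaller still; see also~\cite{BBC}. By a \emph{measure of maximal entropy} we mean an invariant probability measure on $J_R$ of entropy $\htop(R)$.

In \cite[Conjecture~2]{FR25} they conjecture that every rational map has a unique measure of maximal entropy, and that the repelling periodic points, counted without multiplicity, equidistribute towards it. They prove this for tame maps with zero Lyapunov exponent, and point out that Lyubich's method gives uniqueness when $\rho_R(\PK)=1$. Together, these two cases cover all tame maps, and hence all maps in residue characteristic zero. Their companion conjecture, in which periodic points are weighted by their local degrees, is studied in~\cite{Bot}.

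Our main result is that the conjecture fails over every other field.

\begin{letthm}\label{thm:A}
Suppose that $K$ has positive residue characteristic, and let $k\ge1$. There are an integer $\lambda\ge2$ and a non-empty open set of polynomials $P\in K[z]$ of degree $k\lambda$ with the following properties.
\begin{enumerate}
\item $\htop(P)=\log\lambda$, and $J_P$ is a bounded subset of $\HK$.
\item $P$ has exactly $k$ ergodic measures of maximal entropy. They are mixing and their supports are pairwise disjoint.
\end{enumerate}
\end{letthm}

The polynomials are explicit. Since they form an open set, over $\mathbb{C}_p$ they can be taken with algebraic coefficients.

\begin{letcor}\label{cor:B}
Every polynomial over $K$ of degree at least two has a unique measure of maximal entropy if and only if $K$ has residue characteristic zero.
\end{letcor}

Here is the idea of the construction. The preimage of the unit disc consists of $k$ pairs of discs, and each pair defines a polynomial-like map of degree $\lambda$. Wild ramification merges the preimages of a point that is too close to the Gauss point. For each pair there is a limiting distance at which almost surely nothing merges, so the balanced measure of the pair has entropy $\log\lambda$. A backward orbit that switches from one pair to another falls short of this distance. It makes up the deficit only at increasingly rare steps, and each of these steps merges preimages. The resulting loss exceeds what is gained from the freedom to switch. The model for this slow recovery is Hofbauer's potential on the full shift with two equilibrium states~\cite{Hof}.

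\subsection*{Repelling cycles}
The polynomials of Theorem~\ref{thm:A} have no classical Julia point. Our second result characterizes the maps with this property.

Hsia~\cite{Hsi} conjectured that the classical repelling periodic points are dense in $J_R\cap\PK$; see \cite[Conjecture~17.1]{Trends} for the statement over a general field. Over $\mathbb{C}_p$, B\'ezivin~\cite{Bez} showed that it suffices to find one such point. The conjecture was proved by Okuyama~\cite{Oku} when the Lyapunov exponent is positive, and for tame maps the existence of such a point follows from \cite[Corollaire~D]{FR25}. More recently, Truong~\cite{Tru} treated cubic maps, and Fan, Nie and Wang~\cite{FNW} treated all maps with coefficients in $\overline{\mathbb{Q}}_p$.

In positive characteristic the conjecture needs a correction, much as Montel's theorem allows two exceptional points. We write $\|R'\|$ for the spherical derivative.

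\begin{letthm}\label{thm:C}
For $R\in K(z)$ of degree at least two, the following are equivalent.
\begin{enumerate}
\item $R$ has a classical repelling periodic point.
\item $J_R$ contains a classical point.
\item $J_R$ is not a bounded subset of $\HK$.
\item The functions $\|(R^m)'\|$, $m\ge1$, are not uniformly bounded.
\end{enumerate}
When they hold, either the classical repelling periodic points are dense in $J_R$, or $K$ has positive characteristic and there are at most two such points.
\end{letthm}

In each positive characteristic there are maps with exactly one, and with exactly two, classical repelling periodic points (Example~\ref{ex:two}). The main implication is (4)$\Rightarrow$(1). Its proof allows recurrent and wildly ramified critical points, and does not depend on the characteristic. The last assertion uses the classical homoclinic argument, as in~\cite{Bez}, and the Riemann--Hurwitz formula.

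\subsection*{Plan}
In \S\ref{s:prelim} we fix notation and prove a lemma on the entropy of polynomials. Theorem~\ref{thm:A} and Corollary~\ref{cor:B} are proved in \S\ref{s:mme}, and Theorem~\ref{thm:C} in \S\ref{s:rep}. These two sections are independent. We end in \S\ref{s:open} with examples and two conjectures.

\section{Conventions, notation and background}\label{s:prelim}

\subsection{Balls and depth}
For the facts recalled in this subsection and the next, see \cite{BR,Ben,FR10}. We write $\cO$ for the valuation ring and $\xi$ for the Gauss point. The \emph{depth} of $x\in\PB$ is $t(x)=-\log\diam(x)$. It is the hyperbolic distance from $x$ to $\xi$, and it is infinite exactly on $\PK$. The sets $\{t\le C\}$ are closed.

A \emph{closed ball} $U$ is the complement of a component of $\PB\setminus\{x\}$, where $x$ is of type II or III. We write $\partial U=x$. A \emph{disc} is a closed ball that does not contain $\infty$. Two closed balls avoiding $\xi$ are nested or disjoint. An element of $\mathrm{PGL}_2(\cO)$ carries such a ball $U$ to a disc centred at $0$ of radius $\rad U=e^{-t(\partial U)}<1$.

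A non-constant power series $f=\sum c_mT^m$ converging on the disc $U=\{|T|\le r\}$ maps $U$ onto a disc, and $\partial U$ to its boundary point. Moreover,
\begin{equation}\label{eq:newton}
\rad f(U)=\max_{m\ge1}|c_m|r^m .
\end{equation}
The largest index realizing the maximum is the degree $\deg(f|U)$. It equals the local degree of $f$ at $\partial U$.

\subsection{Rational maps}\label{ss:rational}
Let $R$ have degree $d\ge2$. The image of a closed ball is a closed ball or all of $\PB$. The support of $\rho_R$ is $J_R$, and $\rho_R(R(U))\le d\,\rho_R(U)$. The measure $\rho_R$ has no atom unless $R$ has potential good reduction, in which case $J_R$ is a point of type II. The backward orbit of a point of $\HK\cup J_R$ has $J_R$ in its closure. If an open set $O$ meets $J_R$, then $R^m(O)\supseteq J_R$ for all large $m$. A classical periodic point lies in $J_R$ if and only if it is repelling.

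The function $\|R'\|$ is continuous on $\PB$ and satisfies the chain rule. For separable $R$ we use two results from~\cite{FR25}. The first is Corollaire~3.5 there:
\begin{equation}\label{eq:cob}
\log\|R'\|(x)\le t(x)-t(R(x))\qquad(x\in\HK).
\end{equation}
The second is Lemme~3.8: there is $C>0$ such that, for every non-critical $z\in\PK$, the map $R$ is univalent on the open ball of radius $C\|R'\|(z)$ about $z$, and multiplies distances there by $\|R'\|(z)$.

\subsection{Entropy of polynomials}\label{ss:entropy}
Let $P$ be a polynomial of degree at least two, and $U_0$ a disc whose preimage is a union of strictly smaller discs inside $U_0$. Let $\cD_m$ be the finite set of components of $P^{-m}(U_0)$. They are discs, and their boundary points are exactly the points of $P^{-m}(\partial U_0)$.

The set $J_P$ is the boundary of $\bigcap_mP^{-m}(U_0)$. Hence the intersection of a nested sequence of discs $U_m\in\cD_m$ contains exactly one point of $J_P$, the limit of the $\partial U_m$. So the $\cD_m$ induce increasingly fine clopen partitions of $J_P$ that separate points, and $J_P$ is metrizable. We denote by $U_m(x)$ the element of $\cD_m$ containing $x\in J_P$.

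Let $\cA\subseteq\cD_1$ be a non-empty subfamily, with total degree $\lambda=\sum_{U\in\cA}\deg(P|U)$. Let $J_\cA$ be the set of points of $J_P$ whose orbit stays in the discs of $\cA$, and $\cD_m^\cA$ the set of discs of $\cD_m$ that meet $J_\cA$. The formula
\[
\mu_\cA(U)=\lambda^{-m}\deg(P^m|U)\qquad(U\in\cD^\cA_m)
\]
defines a probability measure on $J_\cA$. For $U\in\cD^\cA_m$ and a Borel set $B$ we have $\mu_\cA(U\cap P^{-m}B)=\mu_\cA(U)\mu_\cA(B)$. Thus $\mu_\cA$ is invariant and mixing, and the letters of the itinerary in $\cA$ are independent and identically distributed.

\begin{Lem}\label{lem:entropy}
Let $\mu$ be an invariant probability measure on $J_P$, and $H_m$ the $\mu$-entropy of the partition $\cD_m$.
\begin{enumerate}
\item $h(\mu)\le\liminf H_m/m$.
\item If $\mu(J_\cA)=1$, then $h(\mu)\le\log\lambda$, and equality forces $\mu=\mu_\cA$.
\item If, for $\mu_\cA$-almost every $x$, we have $\deg(P|U_m(x))=1$ for large $m$, then $h(\mu_\cA)=\log\lambda$.
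\end{enumerate}
\end{Lem}

\begin{proof}
The partition $\cD_{m+l}$ refines $\bigvee_{i=0}^{l}P^{-i}\cD_m$, and $h(\mu)=\lim_m h(\mu,\cD_m)$. This gives (1).

For (2), define a probability measure $\nu$ on $J_\cA$ by
\[
\nu(U)=\lambda^{-1}\deg(P|U)\,\mu(P(U))\qquad(U\in\cD_m^\cA,\ m\ge1).
\]
Let $E_m=\sum_{U\in\cD_m^\cA}\mu(U)\log(\mu(U)/\nu(U))$ be the relative entropy on $\cD_m$. It is non-negative and non-decreasing in $m$. By invariance,
\[
H_m-H_{m-1}=\sum_{U\in\cD^\cA_m}\mu(U)\log\frac{\mu(P(U))}{\mu(U)}\le\log\lambda-E_m .
\]
By (1), $h(\mu)\le\log\lambda-\lim E_m$. Equality $h(\mu)=\log\lambda$ therefore forces $\mu=\nu$, and induction on $m$ then gives $\mu=\mu_\cA$.

For (3), let $l\ge m$, $U\in\cD^\cA_m$, and let $U'\in\cD^\cA_l$ lie in $P(U)$. The conditional $\mu_\cA$-probability of $U$ given $P^{-1}(U')$ is $\deg(P|U)/\lambda$. Hence
\[
h(\mu_\cA)\ge\lim_{l\to\infty}H_{\mu_\cA}(\cD_m\mid P^{-1}\cD_l)=\int\log\frac{\lambda}{\deg(P|U_m(x))}\,d\mu_\cA(x).
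\]
The right side tends to $\log\lambda$ by dominated convergence.
\end{proof}

\section{Polynomials with several measures of maximal entropy}\label{s:mme}

In this section $K$ has residue characteristic $p>0$, and $k\ge1$ is fixed. We construct the polynomials in \S\ref{ss:construction} and describe one backward step in \S\ref{ss:deficit}. We then bound the entropy from above (\S\ref{ss:count}) and show that each pair of discs attains the bound (\S\ref{ss:recovery}).

\subsection{The construction}\label{ss:construction}
Fix a power $b$ of $p$ with $b\ge8kp^4$, and put
\begin{gather*}
N=b-1,\qquad \theta=\frac pN,\qquad M=p^4b,\qquad \lambda=b^3+Nb^2,\\
j=\theta(b^3-1)=p(b^2+b+1),\qquad \ell=\frac{Nb^3}{b^3-1},\qquad \Lambda=b+\frac1p .
\end{gather*}
We will use that
\begin{equation}\label{eq:sizes}
\ell=N+\ell/b^3<b,\qquad p<\theta\ell<2p,\qquad \Lambda+\theta\ell<b+p+1<2b .
\end{equation}

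Choose $\pi\in K$ with $0<|\pi|<1$. If $K$ has characteristic zero, take $\pi^{2b}=p$. Let $v$ be the valuation with $v(\pi)=1$, and $v_x$ its extension to polynomials given by a point $x$. In this section depth is measured in the same unit. The ideal $I=\{c\in K: v(c)\ge2b\}$ contains $p$. Choose $\beta_0,\beta_1,\beta_2\in K$ with
\[
v(\beta_0)=N-p,\qquad v(\beta_1)=b,\qquad v(\beta_2)=\Lambda+\theta\ell-1>b .
\]

We use $2k$ indices $a=(F,i)$ and $a=(G,i)$, with $1\le i\le k$. We call $F$ or $G$ the \emph{type} of $a$, and $i$ its \emph{class}. Choose points $w_a\in\cO$ with distinct residues, and write $z_i=w_{(F,i)}$. Set
\[
\begin{array}{llll}
\text{type }F:& e_a=1,& n_a=b^3,& g_a(X)=\beta_0X^{j+1},\\[2pt]
\text{type }G:& e_a=N,& n_a=b^2,& g_a(X)=\beta_1X^{pb^2+1}+\beta_2X^p,
\end{array}
\]
and $d_a=e_an_a$. Let $a$ have class $i$. For each $a'$ of another class, choose $y_{a,a'}$ with $y_{a,a'}^{n_a}=w_{a'}-z_i$. Define
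\[
Z_a(X)=\prod_{a'\text{ not of class }i}\bigl(X^{e_a}-y_{a,a'}\bigr)^{p^4n_a/b},\qquad
h_a(X)=z_i+g_a(X)Z_a(X).
\]
The polynomial $h_a$ has coefficients in $\cO$, and $\deg h_a\le2kp^4b^2\le d_a/2$.

Choose $\gamma_a$ with $\gamma_a^{d_a}\prod_{a'\ne a}(w_a-w_{a'})^{d_{a'}}=\pi^{Nb^3}$. Then $v(\gamma_a)=N$ in type $F$ and $v(\gamma_a)=b$ in type $G$. Let $V_a$ be the disc $\{|z-w_a|\le|\gamma_a|\}$, with coordinate $X=(z-w_a)/\gamma_a$.

\begin{Lem}\label{lem:glue}
There is a non-empty open set of polynomials $P$ of degree $k\lambda$ such that, for every $a$,
\begin{equation}\label{eq:model}
P(w_a+\gamma_aX)\equiv X^{d_a}+h_a(X)\pmod{I[X]} .
\end{equation}
\end{Lem}

\begin{proof}
The condition is open. Put $E_a(z)=\prod_{a'\ne a}\bigl((z-w_{a'})/(w_a-w_{a'})\bigr)^{d_{a'}}$ and
\[
P(z)=\pi^{-Nb^3}\prod_a(z-w_a)^{d_a}+\sum_a h_a\Bigl(\frac{z-w_a}{\gamma_a}\Bigr)E_a(z).
\]
This polynomial has degree $\sum d_a=k\lambda$. On $V_a$, the first term and the term of index $a$ add up to $(X^{d_a}+h_a(X))E_a$. Every $d_{a'}$ is divisible by $b^2$, so $E_a\equiv1$ modulo $p$ and $\gamma_a^{b^2}$, both of which lie in $I$. For $a'\ne a$, the factor $h_{a'}$ has valuation at least $-Nb^3/2$ on $V_a$, while $E_{a'}$ has valuation at least $Nb^3$. So the remaining terms lie in $I[X]$.
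\end{proof}

Fix such a $P$. It maps $V_a$ onto the closed unit disc $U_0$ with degree $d_a$, and hence $P^{-1}(U_0)=\bigcup_aV_a$. We use the notation of \S\ref{ss:entropy}. The two discs of class $i$ form a family $\cA_i$ of total degree $\lambda$. We write $J_i=J_{\cA_i}$ and $\mu_i=\mu_{\cA_i}$.

\subsection{The deficit}\label{ss:deficit}
A \emph{point of level $m$} is a point of $P^{-m}(\xi)$, that is, the boundary point of a disc of $\cD_m$. If $m\ge1$, it lies in some $V_a$, which gives it a type and a class. For such a point $y$, of class $i$, put
\[
s(y)=v_y(z-z_i),\qquad u(y)=\ell-s(y),\qquad \delta(y)=\Lambda+\theta s(y)-t(y).
\]
We call $\delta(y)$ the \emph{deficit} of $y$. In type $G$ we have $s(y)=0$.

The disc $\{v(z-z_i)\ge\ell\}$ is given in $V_{(F,i)}$ by $v(X)\ge\ell/b^3$. When $v(X)=\ell/b^3$, both $X^{b^3}$ and $\beta_0X^{j+1}$ have valuation $\ell$. So this disc is mapped into itself, and contains no point of any level. Therefore $0<u(y)\le\ell$.

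\begin{Lem}\label{lem:step}
Every point of level at least $1$ has positive deficit. Let $y$ be such a point, $x\in P^{-1}(y)$, and $D$ the local degree of $P$ at $x$.
\begin{enumerate}
\item If $D\ge M$, then $\delta(x)>1/(2p)$.
\item If $x$ and $y$ have different classes, then $D\ge M$.
\item Suppose that they have the same class and $x$ has type $F$. Then $u(x)=u(y)/b^3$ and $\delta(x)\le\delta(y)$, with equality if $D<M$. If $\delta(x)\le1/(2p)$, then $D=1$.
\item Suppose that they have the same class and $x$ has type $G$. Then
\[
\max\{\delta(x),\ p\,\delta(x)-\theta u(y)\}\le\delta(y).
\]
If $D<M$, then equality holds. In that case $D=1$ if $(p-1)\delta(x)<\theta u(y)$, and $D=p$ otherwise.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $x\in V_a$ have class $i$. In the coordinate $X$, it is the boundary point of a disc of depth $\tau\ge0$. Put $\sigma=v_x(X)\le\tau$. The definitions give
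\begin{equation}\label{eq:deficit}
\delta(x)=1+p+\tfrac1p+\theta\sigma-\tau\ \text{ in type }F,\qquad
\delta(x)=\tfrac1p-\tau\ \text{ in type }G.
\end{equation}
At level $1$ we have $\tau=0$, so the deficit is positive. Assertions (1)--(4) show that $\delta(y)>0$ implies $\delta(x)>0$. By induction on the level, we may thus assume $\delta(y)>0$ while proving them. By \eqref{eq:sizes}, this gives $t(y)<b+p+1<2b$.

Choose a centre $X_0$ of the disc of $x$ with $v(X_0)=\sigma$, and expand $P=\sum c_mT^m$ in $T=X-X_0$. The $c_m$ lie in $\cO$. By \eqref{eq:newton},
\begin{equation}\label{eq:min}
t(y)=\min_{m\ge1}\bigl(v(c_m)+m\tau\bigr),
\end{equation}
and $D$ is the largest index realizing the minimum. Both $X^{d_a}$ and $Z_a$ are $M$-th powers of polynomials over $\cO$. As $p\in I$, the congruence \eqref{eq:model} gives
\begin{equation}\label{eq:low}
\sum_{m\ge1}c_mT^m\equiv Z_a(X_0)\bigl(g_a(X_0+T)-g_a(X_0)\bigr)\pmod{I,\ T^M}.
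\end{equation}
We also note that
\begin{equation}\label{eq:frob}
(X_0^{e_a}-y_{a,a'})^{n_a}\equiv X_0^{d_a}+z_i-w_{a'}\pmod p .
\end{equation}

(1) If $D\ge M$, then $\tau\le t(y)/M<2/p^4\le1/(2p)$. Now apply \eqref{eq:deficit}.

(2) Let $y\in V_{a'}$, with $a'$ of another class. Then $P$ sends the centre $X_0$ into $V_{a'}$. The coefficients of $g_a$ have valuation at least $N-p$, so the right side of \eqref{eq:frob} does too. Hence
\[
v(Z_a(X_0))\ge p^4(N-p)/b\ge p^4/2\ge2p+2 .
\]
By \eqref{eq:low}, $v(c_m)\ge b+p+1>t(y)$ for $1\le m<M$. Thus $D\ge M$.

From now on $y$ has class $i$. Then $X_0^{d_a}+z_i$ has the residue of a centre of class $i$, so $Z_a(X_0)$ is a unit by \eqref{eq:frob}. We claim that
\begin{equation}\label{eq:s}
s(y)=v_x(P-z_i)=d_a\sigma .
\end{equation}
In type $G$ this holds because $s(y)<\ell<b\le v_x(g_a)$. In type $F$ we have $\sigma<\ell/b^3$, and so $b^3\sigma<\min\{\ell,\ N-p+(j+1)\sigma\}$. This proves the claim.

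(3) We have $s(x)=N+\sigma$, so \eqref{eq:s} and \eqref{eq:sizes} give $u(x)=u(y)/b^3$. Put $L=N-p+j\sigma+\tau$. From $j=\theta(b^3-1)$ we get
\[
\Lambda+\theta s(y)-L=\delta(x).
\]
Since $p$ divides $j$, the congruence \eqref{eq:low} gives $v(c_1)+\tau=L$. For $1<m<M$ it gives
\[
v(c_m)+m\tau\ge\min\{2b,\ L+(m-1)(\tau-\sigma)\}.
\]
So $t(y)\le L$, that is, $\delta(x)\le\delta(y)$. If $D<M$, then equality holds and $(D-1)(\tau-\sigma)=0$. Finally, suppose $\delta(x)\le1/(2p)$. Then $D<M$ by (1), and $\tau>1>\sigma$ by \eqref{eq:deficit}. Hence $D=1$.

(4) The right side of \eqref{eq:low} is now congruent to
\[
Z_a(X_0)\bigl(\beta_1X_0^{pb^2}\,T+\beta_2T^p\bigr).
\]
By \eqref{eq:s}, $pb^2\sigma=\theta s(y)$. So the terms of index $1$ and $p$ in \eqref{eq:min} are
\[
L_1=b+\theta s(y)+\tau,\qquad L_p=\Lambda+\theta\ell-1+p\tau,
\]
and the other terms of index less than $M$ are at least $2b$. By \eqref{eq:deficit},
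\[
\Lambda+\theta s(y)-L_1=\delta(x),\qquad \Lambda+\theta s(y)-L_p=p\,\delta(x)-\theta u(y).
\]
All the assertions of (4) follow.
\end{proof}

\subsection{Counting backward orbits}\label{ss:count}
For a point $x$ of level $m\ge1$, let $\mathrm{sw}(x)$ be the number of indices $0\le i\le m-2$ such that $P^i(x)$ and $P^{i+1}(x)$ have different classes.

\begin{Prop}\label{prop:count}
There is $C>0$ such that $\sum_{x\in P^{-m}(\xi)}2^{\mathrm{sw}(x)}\le C\lambda^m$ for all $m\ge1$.
\end{Prop}

\begin{proof}
For $y$ of level at least $1$, put $\e(y)=\min\{\delta(y),1/(2p)\}$. Let $r(y)$ be the least integer $r\ge0$ with $\theta u(y)\le b^{3r}\e(y)$. Define
\[
\Psi(y)=\e(y)^{-1/2}\bigl(1-\tfrac18\,4^{-r(y)}\bigr)\ge1 .
\]
Let $S_F$ and $S_G$ be the sums of $\Psi$ over the preimages of $y$ in the class of $y$, of type $F$ and $G$ respectively. Let $S'$ be the sum over the other preimages. By induction on $m$, it suffices to prove that
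\begin{equation}\label{eq:super}
S_F+S_G+2S'\le\lambda\Psi(y).
\end{equation}
Write $\e=\e(y)$ and $r=r(y)$.

By Lemma~\ref{lem:step}(1),(3), a point $x$ counted in $S_F$ has $\e(x)\ge\e$ and $r(x)\le\max\{r-1,0\}$. There are at most $b^3$ such points, so
\[
S_F\le b^3\e^{-1/2}\bigl(1-\tfrac18\,4^{-\max\{r-1,0\}}\bigr).
\]

By Lemma~\ref{lem:step}(1),(4), a point $x$ counted in $S_G$, of local degree $D$, has $\e(x)\ge\e/D$. So $\Psi(x)\le D^{1/2}\e^{-1/2}$. The local degrees add up to $Nb^2$, and therefore $S_G\le Nb^2\e^{-1/2}$. If $r=0$, then $\theta u(y)\le\delta(y)$, which rules out $D=1$. In that case $S_G\le Nb^2(2\e)^{-1/2}$.

We have $b^3\ge\lambda/2$ and $Nb^2\ge\lambda/3$. For $r\ge1$ we obtain
\[
\frac{S_F+S_G}{\lambda}\le\e^{-1/2}\bigl(1-\tfrac14\,4^{-r}\bigr)=\Psi(y)-\tfrac18\,4^{-r}\e^{-1/2}.
\]
For $r=0$ we obtain
\[
\frac{S_F+S_G}{\lambda}\le\e^{-1/2}\Bigl(\tfrac78-\tfrac13\bigl(\tfrac78-\tfrac1{\sqrt2}\bigr)\Bigr)\le\Psi(y)-\tfrac1{20}\,\e^{-1/2}.
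\]
Next, $4^{-r}\e^{-1/2}\ge1/(4\sqrt{2p})$. This is clear for $r=0$. For $r\ge1$ it follows from $16^{r-1}\e\le b^{3(r-1)}\e<\theta u(y)<2p$. In all cases, then,
\[
\frac{S_F+S_G}{\lambda}\le\Psi(y)-\frac1{80\sqrt{2p}} .
\]

Finally, by Lemma~\ref{lem:step}(1),(2), the sum $S'$ has at most $k\lambda/M$ terms, each at most $\sqrt{2p}$. Since $M\ge8kp^8\ge320kp$, we get $2S'/\lambda\le1/(80\sqrt{2p})$. This proves \eqref{eq:super}.
\end{proof}

\subsection{Recovery of the deficit}\label{ss:recovery}

\begin{Prop}\label{prop:recovery}
For each $i$ we have $h(\mu_i)=\log\lambda$.
\end{Prop}

\begin{proof}
The itinerary of $\mu_i$-almost every $x$ contains each word $GF^r$ infinitely often. Fix such an $x$, and put $x_m=\partial U_m(x)$. We first show that $\delta(x_m)\to0$.

Fix $r$, and read the numbers $\delta(P^n(x_m))$ from $n=m-1$ down to $n=0$. The first is at most $p+2$ by \eqref{eq:deficit}, and they never increase, by Lemma~\ref{lem:step}(3),(4). Suppose that the word $GF^r$ starts at time $n\le m-r-2$. Then $u(P^{n+1}(x_m))\le\ell b^{-3r}$, and so
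\[
\delta(P^n(x_m))\le\frac{\delta(P^{n+1}(x_m))+\theta\ell b^{-3r}}p .
\]
The number of such times tends to infinity with $m$. Hence $\limsup\delta(x_m)\le\theta\ell b^{-3r}/(p-1)$. As $r$ is arbitrary, $\delta(x_m)\to0$.

The itinerary of $P(x)$ begins with $F^{r_0}G$ for some $r_0\ge0$. So $u(P(x_m))$ equals the positive constant $\ell b^{-3r_0}$ for large $m$. By Lemma~\ref{lem:step}(1),(3),(4), the local degree of $P$ at $x_m$ is $1$ for large $m$. Now apply Lemma~\ref{lem:entropy}(3).
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $P$ be as in Lemma~\ref{lem:glue}. Points of every level have depth less than $2b$, so $J_P\subseteq\{t\le2b\}$.

Let $\mu$ be an invariant probability measure on $J_P$. Let $Q$ be the set of $x\in J_P$ such that $x$ and $P(x)$ have different classes. Jensen's inequality and Proposition~\ref{prop:count} give
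\[
H_m+(m-1)\mu(Q)\log2\le\log\sum_{x\in P^{-m}(\xi)}2^{\mathrm{sw}(x)}\le m\log\lambda+\log C .
\]
By Lemma~\ref{lem:entropy}(1),
\[
h(\mu)+\mu(Q)\log2\le\log\lambda .
\]
With Proposition~\ref{prop:recovery} and the variational principle, this shows that $\htop(P)=\log\lambda$ and that $\mu_1,\dots,\mu_k$ have maximal entropy. These measures are mixing, and they are carried by the disjoint compact sets $J_i$.

Conversely, let $\mu$ be ergodic of entropy $\log\lambda$. Then $\mu(Q)=0$, so $\mu$ is carried by one of the $J_i$. By Lemma~\ref{lem:entropy}(2), $\mu=\mu_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
One implication is Theorem~\ref{thm:A} with $k=2$. For the other, let $K$ have residue characteristic zero and let $P$ have degree $d\ge2$. If $P$ has potential good reduction, then $J_P$ is a point. Otherwise $\rho_P$ has entropy $\log d$, by \cite[Corollaire~F]{FR10} and \cite[Th\'eor\`eme~C]{FR25}. We conclude by Lemma~\ref{lem:entropy}(2), with $U_0$ a large disc and $\cA=\cD_1$.
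\end{proof}

\section{Growth of the derivative and repelling cycles}\label{s:rep}

This section proves Theorem~\ref{thm:C}. The field $K$ is again arbitrary. Fix $R$ of degree $d\ge2$, write $\rho=\rho_R$, and put
\[
\varphi_m=\log\|(R^m)'\|,\qquad L_m=\max_{0\le l\le m}\ \sup_{\PB}\varphi_l\ge0 .
\]
We first bound depth in terms of $L_m$ (\S\ref{ss:depth}). When $L_m$ is unbounded, we find a branch with large derivative that covers a ball of definite mass (\S\ref{ss:branch}), and close it into a repelling cycle (\S\ref{ss:closing}).

\subsection{Depth and derivative}\label{ss:depth}

\begin{Lem}\label{lem:depth}
There is $c>0$ such that $t(x)\le2L_m+t(R^m(x))+c$ for every $m\ge0$ and every $x$ of type II or III.
\end{Lem}

\begin{proof}
The map $R$ is Lipschitz for the chordal metric. So there is $r_0<1$ such that each ball of radius $r_0$ is mapped into a ball of radius less than $1$. Put $c=-2\log r_0$. We claim that
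\begin{equation}\label{eq:alt}
t(x)\le\max\Bigl\{t(R(x))+\varphi_1(x),\ \frac{t(R(x))+c}2\Bigr\}.
\end{equation}
This is clear if $r=\diam(x)>r_0$. Otherwise, after isometric changes of coordinates, $x$ bounds the disc $\{|z|\le r\}$ and $R=\sum_{n\ge1}a_nz^n$ with $|a_n|\le r_0^{-n}$. Then $\diam R(x)\le\max\{|a_1|r,(r/r_0)^2\}$ by \eqref{eq:newton}, and $|a_1|\le\|R'\|(x)$. This gives \eqref{eq:alt}.

Let $T$ be the largest depth among $x,R(x),\dots,R^m(x)$. Start at a time where it is attained, and apply the first bound in \eqref{eq:alt} until either the second one holds or time $m$ is reached. We get $T\le L_m+\max\{t(R^m(x)),(T+c)/2\}$, and the lemma follows.
\end{proof}

\subsection{Branches with large derivative}\label{ss:branch}
In this subsection and the next we assume that $L_m\to\infty$. Then $R$ is separable. It does not have potential good reduction, since good reduction implies $\|R'\|\le1$, and conjugation changes the $\varphi_m$ by a bounded amount. So $\rho$ has no atom.

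After a conjugation, $\xi$ separates two points of $J_R$. Then there is $\eta_0>0$ such that every closed ball containing $\xi$ has mass at least $\eta_0$. Put $\eta=\eta_0/d$, and call a set \emph{light} if its mass is less than $\eta$. The image of a light closed ball has mass less than $\eta_0$, so it is a closed ball avoiding $\xi$.

Consider the closed balls that avoid $\xi$ and are not light. The intersection of a chain of such balls has mass at least $\eta$. It is therefore not a point, and is again such a ball. So each of them contains a minimal one. The minimal ones are disjoint, hence finite in number. In particular, the boundary points of all these balls have depth at most some constant $t_*$.

\begin{Lem}\label{lem:branch}
There are arbitrarily large $L$ for which one can find a closed ball $U$ and $l\ge0$ with the following properties. The sets $R^i(U)$, $0\le i\le l$, are closed balls avoiding $\xi$. The ball $V=R^l(U)$ is not light. Moreover,
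\[
\varphi_l(\partial U)\ge L-1-t_*,\qquad t(\partial R^i(U))\le2L+t_*+c\quad(0\le i\le l).
\]
\end{Lem}

\begin{proof}
Take $m$ such that $L=L_m=\sup\varphi_m$ is large, and $z\in\PK$ with $\varphi_m(z)\ge L-1$. For $\tau>0$, let $B_\tau$ be the closed ball of radius $e^{-\tau}$ about $z$. Consider the set of $\tau$ such that $R^i(B_\tau)$ is light for all $0\le i\le m$. It contains all large $\tau$. It is open, since $R^i(B_\tau)=\bigcap_{\tau'<\tau}R^i(B_{\tau'})$. So it is an interval $(\tau_0,\infty)$.

For $\tau>\tau_0$, the map $R^m$ sends $B_\tau$ onto a closed ball avoiding $\xi$. The maximum principle gives $\varphi_m(\partial B_\tau)\ge L-1$, and then $\tau\ge L-1$ by \eqref{eq:cob}. Thus $\tau_0>0$. Put $U=B_{\tau_0}$. By continuity, $\varphi_m(\partial U)\ge L-1$.

Let $l\le m$ be the least index such that $V=R^l(U)$ is not light. By \eqref{eq:cob}, $\varphi_{m-l}(\partial V)\le t(\partial V)\le t_*$. This gives the first inequality, and Lemma~\ref{lem:depth} gives the second.
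\end{proof}

The next lemma bounds the effect of the critical points on such a branch, independently of its length. For classical $y,y'\in V$, put
\[
\langle y,y'\rangle=\log\frac{\rad V}{|y-y'|}\ge0,
\]
where the distance is chordal.

\begin{Lem}\label{lem:mean}
Suppose that $U,R(U),\dots,R^l(U)=V$ are closed balls avoiding $\xi$, and let $\Delta$ be the degree of $g=R^l\colon U\to V$. Let $\mathcal V$ be the list of images under $g$ of the zeros of $g'$ in $U$, repeated with multiplicity. Then $\#\mathcal V\le2d\Delta$, and every classical $y\in V$ has a preimage $z\in U$ with
\[
\varphi_l(z)\ge\varphi_l(\partial U)-\frac1\Delta\sum_{w\in\mathcal V}\langle y,w\rangle .
\]
\end{Lem}

\begin{proof}
The differential of $R$ has $2d-2$ zeros. Those in $R^i(U)$ account for at most $(2d-2)\deg(R^i|U)$ zeros of $g'$. If there is one, then $R$ has degree at least $2$ on $R^i(U)$. So the degrees $\deg(R^i|U)$ that occur are bounded by $\Delta/2,\Delta/4,\dots$, and $\#\mathcal V\le2d\Delta$.

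In isometric coordinates, Weierstrass preparation gives
\[
|g'(z)|=e^{\varphi_l(\partial U)}\prod_{g'(\zeta)=0}\frac{|z-\zeta|}{\rad U},\qquad
\frac{|g(\zeta)-y|}{\rad V}=\prod_{g(z)=y}\frac{|\zeta-z|}{\rad U},
\]
where the products run over zeros in $U$, with multiplicity. Hence the right side of the stated inequality is the mean of $\varphi_l$ over the $\Delta$ preimages of $y$.
\end{proof}

\subsection{Closing a branch}\label{ss:closing}

\begin{Prop}\label{prop:closing}
If $L_m\to\infty$, then $R$ has a classical repelling periodic point.
\end{Prop}

\begin{proof}
Take a sequence of branches given by Lemma~\ref{lem:branch}, with $L\to\infty$. We pass to subsequences freely, and $O(1)$ denotes quantities bounded along the sequence. We may assume that all the balls $V$ contain a fixed closed ball $V_*$ of positive mass.

\emph{Step 1: a horseshoe.} Put $A=16d+1$. As $\rho$ has no atom, $V_*$ contains pairwise disjoint open sets $O_1,\dots,O_A$ that meet $J_R$ and whose boundaries are finite subsets of $\HK$. Fix an iterate $S$ of $R$ with $S(O_a)\supseteq J_R$ for all $a$. Let $E\subset\PK$ be its finite set of critical values.

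For fixed $i$, the ball $R^i(U)$ meets $J_R$, and its radius tends to $0$ by \eqref{eq:cob}. Suppose that its distance to $E$ tends to $0$ for every $i$. Then, along a subsequence, $U$ shrinks to a point of $J_R$ whose whole orbit lies in $E$. That point is preperiodic to a classical cycle in $J_R$. This cycle is repelling, and we are done.

So we may assume that, for some fixed $i$, the ball $R^i(U)$ stays at a distance from $E$ that is bounded below. Replace $U$ by $R^i(U)$ and $l$ by $l-i$. Then
\[
\varphi_l(\partial U)\ge L-O(1),\qquad t(\partial U)\le2L+O(1).
\]
The classical points of $S^{-1}(U)$ stay away from the critical points of $S$, so $\log\|S'\|=O(1)$ at these points. By the univalence statement in \S\ref{ss:rational}, for large $L$ each component of $S^{-1}(U)$ is a closed ball mapped univalently onto $U$. Its radius is comparable to that of $U$. For each $a$, some component $W_a$ meets $O_a$. For large $L$ it contains no boundary point of $O_a$, so $W_a\subseteq O_a$.

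Let $g=R^l|_U$, with $\Delta$ and $\mathcal V$ as in Lemma~\ref{lem:mean}. We obtain a map
\[
F=g\circ S\colon W_1\sqcup\dots\sqcup W_A\to V,
\]
which sends each $W_a\subset V$ onto $V$. Put $T=\max_a\log(\rad V/\rad W_a)\le2L+O(1)$. We identify $V$ isometrically with a disc.

\emph{Step 2: an itinerary that avoids the critical values.} Let $\omega=(\omega_n)$ be a sequence in $\{1,\dots,A\}$. We say that $y$ \emph{follows $\omega$ for $n$ steps} if $F^i(y)\in W_{\omega_i}$ for $0\le i<n$. For classical $w\in V$, let $\kappa(w,\omega)$ be the number of $n\ge0$ such that $w$ follows $\omega$ for $n$ steps and $F^n(w)\in O_{\omega_n}$. These $n$ form an initial interval. If $\kappa=\kappa(w,\omega)$ is finite and a classical point $y$ follows $\omega$ for $\kappa+1$ steps, then
\begin{equation}\label{eq:pot}
\langle y,w\rangle\le\kappa T+O(1).
\end{equation}
Indeed, if $\kappa=0$, then the segment from $y$ to $w$ contains a boundary point of $O_{\omega_0}$, and so $\langle y,w\rangle=O(1)$. If $\kappa\ge1$ and $w\notin W_{\omega_0}$, then $\langle y,w\rangle\le T$. If $w\in W_{\omega_0}$, the Schwarz lemma gives $\langle y,w\rangle\le T+\langle F(y),F(w)\rangle$, and we conclude by induction on $\kappa$.

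Choose a word of length $r$ uniformly at random, and extend it to an $r$-periodic sequence $\omega$. Write $\omega^{(i)}$ for the shift of $\omega$ by $i$. For $n\le r$, the event $\kappa(w,\omega^{(i)})\ge n$ prescribes $n$ letters, so it has probability at most $A^{-n}$. Hence $\min\{\kappa(w,\omega^{(i)}),r\}$ has mean at most $1/(A-1)$. The probability that $\kappa(w,\omega^{(i)})\ge r$ for some $w\in\mathcal V$ and some $i$ is at most $rA^{-r}\#\mathcal V$. For large $r$, Markov's inequality therefore provides an $\omega$ such that $\kappa(w,\omega^{(i)})<r$ for all $w\in\mathcal V$ and all $i$, and
\begin{equation}\label{eq:avg}
\frac1{r\Delta}\sum_{i=0}^{r-1}\sum_{w\in\mathcal V}\kappa(w,\omega^{(i)})\le\frac{2\cdot2d}{A-1}=\frac14 .
\end{equation}

\emph{Step 3: the periodic point.} Take a classical point $y_0$ that follows $\omega$ for $r$ steps. Define $y_n\in W_{\omega_{-n}}$ inductively by requiring that $S(y_n)$ be the preimage of $y_{n-1}$ given by Lemma~\ref{lem:mean}. Then $y_n$ follows $\omega^{(-n)}$ for $r+n$ steps. By \eqref{eq:pot} and \eqref{eq:avg}, the mean of $\log|F'(y_n)|$ over any $r$ consecutive indices $n\ge1$ is at least
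\[
L-T/4-O(1)\ge L/2-O(1).
\]
Here the term $O(1)$ does not depend on $r$. We fix $L$ so large that this mean is positive.

The points that follow a given shift of $\omega$ for $r+1$ steps form finitely many discs. The derivative $F'$ has no zero in these discs, since $F$ would send such a zero to some $w\in\mathcal V$ with $\kappa(w,\omega^{(i)})\ge r$ for some $i$. So $|F'|$ is constant on each of them.

Choose positive multiples $n<n'$ of $r$ such that $y_n$ and $y_{n'}$ lie in the same one of the discs associated with $\omega$. Call it $Y$, and put $\Phi=F^{n'-n}$. Let $Y'$ be the component of $\Phi^{-1}(Y)$ containing $y_{n'}$. Its points follow $\omega$ for $n'-n+r+1$ steps. Hence $Y'\subseteq Y$, and $|\Phi'|$ is constant on $Y'$, equal to $|\Phi'(y_{n'})|>1$. By \eqref{eq:newton}, $Y'$ is strictly smaller than its image $Y$. Rouch\'e's theorem gives a classical fixed point of $\Phi$ in $Y'$. It is a repelling periodic point of $R$.
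\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear, and (4)$\Rightarrow$(1) is Proposition~\ref{prop:closing}. If (4) fails, then by Lemma~\ref{lem:depth} the backward orbit of $\xi$ lies in a set $\{t\le C\}$. This set is closed, so it contains $J_R$. This proves (3)$\Rightarrow$(4).

Assume that these conditions hold. Let $\Sigma$ be the set of $z\in\PK$ such that, for some $m\ge0$, the point $R^m(z)$ is a repelling periodic point and the local degree of $R^m$ at $z$ is non-zero in $K$. It is a forward invariant subset of $J_R$ that contains all classical repelling periodic points.

\emph{Suppose that $\Sigma$ is finite.} At each point of $R^{-1}(\Sigma)\setminus\Sigma$, the local degree vanishes in $K$. Such points exist, because the backward orbit of $\Sigma$ is dense in the infinite set $J_R$. So $K$ has positive characteristic. At a point of local degree $e$, the differential of $R$ vanishes to order at least $e-1$, and to order at least $e$ if $e=0$ in $K$. Summing over $R^{-1}(\Sigma)$ gives
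\[
2d-2\ge d\,\#\Sigma-\#\Sigma .
\]
Thus $\#\Sigma\le2$.

\emph{Suppose that $\Sigma$ is infinite.} Its points are preperiodic, so only finitely many of them lie in the forward orbits of the classical critical points. Choose $z_1\in\Sigma$ outside these orbits. Let $z_0$ be a repelling periodic point to which $z_1$ is mapped with local degree non-zero in $K$. We may assume $z_0=0$. Let $f$ be an iterate of $R$ fixing $0$, with multiplier $\alpha$. On a small disc $B$ about $0$, it has an inverse branch $\psi\colon B\to B$ with $|\psi(z)|=|z/\alpha|$ and $|\psi'|=|\alpha|^{-1}$.

Let $O$ be an open set that meets $J_R$. Choose an iterated preimage $z_2\in O$ of $z_1$, and an iterated preimage $z_3\in B\setminus\{0\}$ of $z_2$. Then some iterate $h$ of $R$ sends $z_3$ to $0$, with local degree $e$ non-zero in $K$. Take a small disc $B'\subset B\setminus\{0\}$ about $z_3$ whose orbit enters $O$, and on which
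\[
|h(z)|=c_0|z-z_3|^e,\qquad |h'(z)|=c_0|e|\,|z-z_3|^{e-1}
\]
for some $c_0>0$. For large $n$, Rouch\'e's theorem gives a solution $z\in B'$ of $h(z)=\psi^n(z)$. It satisfies $c_0|z-z_3|^e=|\alpha|^{-n}|z_3|$. This point is fixed by $f^n\circ h$, with multiplier of absolute value
\[
|\alpha|^n|h'(z)|=\frac{|e|\,|z_3|}{|z-z_3|},
\]
which tends to infinity with $n$. So $O$ contains a classical repelling periodic point. \qed

\section{Examples and conjectures}\label{s:open}

\subsection{Examples}

\begin{Ex}
Take $k=1$ in Theorem~\ref{thm:A}. Then $\mu_1=\rho_P$ has entropy $\log\deg P$, although $J_P$ is a bounded subset of $\HK$. For a tame map, the inclusion $J_R\subset\HK$ is equivalent to $\htop(R)<\log\deg R$, by \cite[Corollaire~D]{FR25}. This example shows that tameness is needed there, even for polynomials.
\end{Ex}

\begin{Ex}\label{ex:two}
Let $K$ have characteristic $p>0$, let $|a|>1$, and put
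\[
R_1(z)=az(1+z)^p,\qquad R_2(z)=z\Bigl(\frac{z+a}{az+1}\Bigr)^p .
\]
Both maps satisfy $R'(z)=R(z)/z$, so every cycle in $K^*$ has multiplier $1$. Hence $0$ is the only classical repelling periodic point of $R_1$, while $0$ and $\infty$ are the only ones of $R_2$. The iterated preimages of $0$ form an infinite set of classical Julia points. So the bound in Theorem~\ref{thm:C} is sharp, and Hsia's conjecture, as usually stated, fails in every positive characteristic.
\end{Ex}

\subsection{Conjectures}
Theorem~\ref{thm:A} leaves open the existence of measures of maximal entropy, and we have not determined the limit distribution of the periodic points in our examples. We propose the following replacements for \cite[Conjecture~2]{FR25}. In both, $R$ is a rational map of degree at least two.

\begin{conj}
The set of ergodic measures of maximal entropy of $R$ is non-empty and finite.
\end{conj}

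\begin{conj}
Every limit of the uniform probability measures on the repelling fixed points of $R^m$ in $\PB$, as $m\to\infty$, is a measure of maximal entropy.
\end{conj}

\end{document}
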